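\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ak}{\mathcal A}
\newcommand{\Ck}{\mathcal C}
\newcommand{\Dk}{\mathcal D}
\newcommand{\Fk}{\mathcal F}
\newcommand{\Pk}{\mathcal P}
\newcommand{\Sw}{\mathsf S}
\newcommand{\Nl}{\mathsf N}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}
\title[Absolute continuity without transversality or separation]{Absolute continuity of Gibbs measures for rational iterated function systems, without transversality or separation}
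\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider hyperbolic iterated function systems on the line that consist of rational functions, have no common fixed point and no exact overlaps, and are not conjugate to a system of M\"obius maps. For \emph{every} such system we prove that the projection of a Gibbs measure is absolutely continuous whenever its entropy exceeds its Lyapunov exponent. No transversality or Diophantine condition is assumed. The result also holds for analytic systems satisfying a doubly exponential bound, and it is stable under smooth perturbations. In particular, on an open and dense set of $C^\infty$ systems whose pressure has its root above $1$, the natural measure is absolutely continuous and the attractor has positive Lebesgue measure. The proof is based on the distribution of the Schwarzian derivative of a long composition. We compute the dimension of this distribution, and we show that absolute continuity holds as soon as this dimension exceeds $1/2$. As applications we treat translation families of polynomials, where no parameter is exceptional, and non-linear Bernoulli convolutions.
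\end{abstract}
\maketitle

\section{Introduction}

Let $\Ak=\{1,\dots,m\}$, $m\ge2$, and let $\Phi=\{f_j\}_{j\in\Ak}$ be an iterated function system (IFS) of smooth contractions of a compact interval $X$, with non-vanishing derivatives. The natural projection
\[
\Pi(\om)=\lim_{n\to\infty}f_{\om_1}\circ\dots\circ f_{\om_n}(x)
\]
maps $\Om=\Ak^\N$ onto the attractor $\Lambda$. Let $\mu$ be an ergodic measure on $\Om$ with entropy $h_\mu$ and Lyapunov exponent $\chi_\mu$. If $h_\mu<\chi_\mu$, then $\Pi_*\mu$ is singular. If $h_\mu>\chi_\mu$, one expects $\Pi_*\mu$ to be absolutely continuous unless the system has some special structure. One such structure is an \emph{exact overlap}: two different words that give the same composition.

This expectation has mostly been confirmed for almost every member of a parametrized family. The transversality method, used by Solomyak \cite{So} for Bernoulli convolutions, was developed by Peres and Schlag \cite{PS} and applied to non-linear systems by Simon, Solomyak and Urba\'nski \cite{SSU}. B\'ar\'any, Simon, Solomyak and \'Spiewak \cite{BSSS} extended it to Gibbs measures that vary with the parameter, such as natural measures and measures with place-dependent probabilities. Their paper is our starting point. For self-similar measures, transversality was removed by Shmerkin \cite{Sh} and by Saglietti, Shmerkin and Solomyak \cite{SSS}. None of these theorems decides the question for a given system. The results for individual systems of Bourgain \cite{Bo12}, Varj\'u \cite{Va} and Kittle \cite{Ki} concern affine or M\"obius maps and need arithmetic assumptions. Algom, Rodriguez Hertz and Wang \cite{ARW} have recently treated convolutions and projections of non-linear fractal measures.

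Dimension is better understood. Hochman \cite{Ho} computed the dimension of self-similar measures under exponential separation, and Rapaport \cite{Ra} did so for analytic systems. B\'ar\'any, Kolossv\'ary and Troscheit \cite{BKT} and K\"aenm\"aki \cite{Ka} showed that exponential separation is generic among analytic systems. For self-similar measures on the line, separation was removed in the solutions of the exact overlaps conjecture by OpenAI \cite{OA} and by Kittle and Kogler \cite{KK}. The analogue of that conjecture for absolute continuity is false: there are singular self-similar measures with $h_\mu>\chi_\mu$ and no exact overlaps, see Simon and V\'ag\'o \cite{SV}.

We show that for rational maps the analogue is true as soon as one leaves the M\"obius group. Here are the two principal consequences of our work; the general statements are in Section \ref{sec:main}.

\begin{thm}\label{thm:rational}
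Let $\Phi$ be a hyperbolic IFS on a compact interval, consisting of rational functions. Suppose that $\Phi$ has no common fixed point and no exact overlaps, and that it is not analytically conjugate to a system of M\"obius maps. Let $\mu$ be the Gibbs measure of a H\"older potential, with $h_\mu/\chi_\mu>1$. Then $\Pi_*\mu$ is absolutely continuous, with a density in $L^q$ for some $q>1$.
\end{thm}

The coefficients are arbitrary real numbers, and distinct compositions may be arbitrarily close to each other.

Let $s(\Phi)$ be the root of the pressure of the potential $s\log|f'_{\om_1}(\Pi\sigma\om)|$, where $\sigma$ is the shift. The Gibbs measure of this potential at $s=s(\Phi)$ has $h_\mu/\chi_\mu=s(\Phi)$. Its projection is the \emph{natural measure}.

\begin{thm}\label{thm:generic}
Consider the $C^\infty$ hyperbolic systems of $m$ maps from $X$ into its interior with $s(\Phi)>1$. They contain a $C^3$-open and $C^\infty$-dense subset on which the natural measure is absolutely continuous. In particular, on this subset $\Lambda$ has positive Lebesgue measure.
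\end{thm}

\subsection{About the proof}
The position of a cylinder of length $n$, known up to the size of the cylinder, carries at most about $\chi_\mu n$ bits. So if $h_\mu>\chi_\mu$, many compositions nearly coincide. To exploit this one needs them not to be super-exponentially close, and this is usually an assumption. Here we prove it for most words. The Schwarzian derivative transforms with the \emph{square} of the derivative, so it has room for $2\chi_\mu n$ bits. We show that its distribution has dimension $\min\{1,h_\mu/2\chi_\mu\}$. Hence more than $\chi_\mu n$ bits are visible at an exponential scale. The use of such dual cocycles to separate compositions comes from \cite{BKT} and, for the Schwarzian, from \cite{Ka}, where injectivity of the dual projection is the hypothesis.

The dimension formula rests on Hochman's inverse theorem. As in \cite{Ki,OA,KK}, we collect at one scale the information that many blocks of letters hold at much finer scales. The entropy inequality of \cite{OA,KK} is applied there using commutativity. We use non-linearity instead: the contributions of different blocks are multiplied by derivatives with non-concentrated ratios, so they rarely cancel.

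The second half of the proof shows that averaging over nearly coincident compositions damps high frequencies. This is an analogue of the restricted spectral gap of \cite{BY,BIS}, but no finite-dimensional Lie group is available. We use the Cauchy--Schwarz inequality to pass to iterated commutators, which, as in the Solovay--Kitaev construction, approach the identity at a controlled rate. Locally they are translations by products of many independent factors. Bourgain's sum-product estimate then applies, in the manner of Bourgain and Dyatlov \cite{BD}.

\subsection{Organization of the paper}
Sections \ref{sec:def} and \ref{sec:main} contain the definitions and the main results, and Section \ref{sec:prelim} the preliminaries. Section \ref{sec:alpha} develops the general properties of the Schwarzian dimension, and Section \ref{sec:formula} computes it. The high-frequency estimate is proved in Section \ref{sec:freq}, which is independent of Section \ref{sec:formula}. The proofs are completed in Section \ref{sec:proofs}. Applications and open questions follow.

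\section{Assumptions, notation and definitions}\label{sec:def}

Logarithms are to base $2$. The letters $C,c$ denote positive constants that may change from line to line, and $A\asymp B$ means $cB\le A\le CB$. We fix $x_0\in X$. For a word $u=u_1\dots u_n$ we write $f_u=f_{u_1}\circ\dots\circ f_{u_n}$, and $[u]$ for its cylinder. A set of words is identified with the union of its cylinders. Put
\[
\Nl f=f''/f',\qquad \Sw f=(\Nl f)'-\tfrac12(\Nl f)^2 .
\]
The chain rules are
\begin{equation}\label{eq:chain}
\Nl f_{uv}=\Nl f_v+f_v'\cdot(\Nl f_u)\circ f_v,\qquad
\Sw f_{uv}=\Sw f_v+(f_v')^2\cdot(\Sw f_u)\circ f_v .
\end{equation}
We use the following assumptions. The first is in force throughout.

\begin{itemize}
\item[(A1)] The maps $f_j:X\to X$ are $C^\infty$, and $0<\gamma_1\le|f_j'|\le\gamma_2<1$.
\item[(A2)] $\Phi$ is \emph{non-projective}: there is no continuous $q:\Lambda\to\R$ with $q=\Sw f_j+(f_j')^2\,q\circ f_j$ on $\Lambda$ for all $j$.
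\item[(A3)] $\Phi$ is \emph{tame}: the $f_j$ extend to holomorphic self-maps of a bounded convex neighbourhood $V\subset\mathbb C$ of $X$, and there is $K>1$ such that, for infinitely many $n$,
\[
\sup_V|f_u-f_v|\le 2^{K^n}\sup_X|f_u-f_v|\qquad\text{for all }u,v\in\Ak^n .
\]
\end{itemize}
Rational systems are always tame (Lemma \ref{lem:analytic}). So is any analytic system whose distinct compositions of length $n$ are at least $2^{-K^n}$ apart for infinitely many $n$. This is much weaker than exponential separation.

By a \emph{Gibbs measure} we mean the invariant Gibbs measure $\mu$ of a H\"older potential on $\Om$. We write $\nu=\Pi_*\mu$ and
\[
\chi=\chi_\mu=-\int\log|f'_{\om_1}(\Pi\sigma\om)|\,d\mu,\qquad
h_\Phi=\lim_{n\to\infty}\frac1nH(f_{\om|n}).
\]
Here $H(f_{\om|n})$ is the Shannon entropy of the random map $f_{\om|n}$; it is subadditive in $n$. If there are no exact overlaps, then $h_\Phi=h_\mu$.

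There is a H\"older function $g>0$ with $\sum_jg(j\om)=1$ such that $\mu$ is stationary for the Markov chain that moves from $\om$ to $j\om$ with probability $g(j\om)$. We write $\om^{(t)}=u_t\om$ for its state at time $t$, so that $u_t\in\Ak^t$. Let $\Prob_\om$ be its law when started at $\om$, and let $(\Fk_t)$ be its filtration. The following facts are standard, see \cite{Bow,Yo}.

\begin{itemize}
\item[(G1)] Conditionally on any other letters, a given block of consecutive letters equals $w$ with probability $\asymp\mu[w]$. Also $\mu[w]\ge2^{-C|w|}$.
\item[(G2)] If two words share their last $\ell$ letters, the conditional laws of the sequences that follow them agree up to a factor $1+O(2^{-c\ell})$. If $\om,\om'$ share their first $\ell$ letters, the same holds for the laws of $(u_t)_t$ under $\Prob_\om$ and $\Prob_{\om'}$.
\item[(G3)] The law of $\om^{(t)}$ tends weakly to $\mu$, uniformly in $\om$. For each $\eps>0$, the words $u\in\Ak^n$ with $\bigl|\log|f_u'(x_0)|+\chi n\bigr|>\eps n$ have exponentially small measure.
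\end{itemize}

Let $\Dk_s$ be the partition of $\R$ into dyadic intervals of length $2^{-\lfloor s\rfloor}$. For a measure or a random variable $\theta$, let $H(\theta;s)$ be its entropy with respect to $\Dk_s$, and let $H(\theta;s'|s)=H(\theta;s')-H(\theta;s)$.

By \eqref{eq:chain}, the limit
\[
Q=\lim_{t\to\infty}\Sw f_{u_t}(\Pi\om)
\]
exists and is uniformly bounded. Let $\eta_\om$ be its law under $\Prob_\om$. We define the \emph{Schwarzian dimension} by
\[
\alpha=\alpha(\Phi,\mu)=\lim_{M\to\infty}\frac{e(M)}M,\qquad e(M)=\inf_{\om\in\Om}H(\eta_\om;M).
\]
The limit exists by Lemma \ref{lem:alpha}. If (A2) fails, then $\eta_\om$ is the point mass at $q(\Pi\om)$. Thus $\alpha>0$ implies (A2).

\section{Main results}\label{sec:main}

\begin{thm}\label{thm:criterion}
Let $\Phi$ satisfy \textup{(A1)} and let $\mu$ be a Gibbs measure. If $\alpha(\Phi,\mu)>1/2$, then $\Pi_*\mu$ is absolutely continuous, with a density in $L^q$ for some $q>1$.
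\end{thm}

The condition $\alpha>1/2$ is open in the system and in the potential (Proposition \ref{prop:open}).

\begin{thm}\label{thm:formula}
Let $\Phi$ satisfy \textup{(A1)--(A3)} and let $\mu$ be a Gibbs measure. Then
\[
\alpha(\Phi,\mu)=\min\Bigl\{1,\frac{h_\Phi}{2\chi_\mu}\Bigr\}.
\]
\end{thm}

Together they give the threshold for absolute continuity. Exact overlaps are allowed.

\begin{thm}\label{thm:threshold}
Let $\Phi$ satisfy \textup{(A1)--(A3)} and let $\mu$ be a Gibbs measure. If $h_\Phi>\chi_\mu$, then $\Pi_*\mu$ is absolutely continuous, with a density in $L^q$ for some $q>1$. If $h_\Phi<\chi_\mu$, then $\Pi_*\mu$ is singular.
\end{thm}

\section{Preliminaries}\label{sec:prelim}

Iterating \eqref{eq:chain} gives bounded distortion to all orders: $\sup|f_u^{(r)}|\le C_r\inf|f_u'|$ for $r\ge1$ and all words $u$. For a left-infinite word $\tau$, the functions $\Nl f_u$ and $\Sw f_u$ converge in every $C^r$ norm as $u$ runs through the suffixes of $\tau$. We denote the limits by $\Nl_\tau$ and $\Sw_\tau$. Condition (A2) says exactly that $\Sw_\tau(x)$ depends on $\tau$ for some $x\in\Lambda$. It implies that $\Lambda$ is not a point, and hence that $\Lambda$ is perfect.

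\begin{lem}\label{lem:analytic}
\textup{(a)} An analytic IFS without a common fixed point fails \textup{(A2)} if and only if it is analytically conjugate to a system of M\"obius maps.

\textup{(b)} An IFS of rational functions satisfies \textup{(A3)}.
\end{lem}

\begin{proof}
(a) If all $\varphi f_j\varphi^{-1}$ are M\"obius, take $q=\Sw\varphi$. Conversely, let $\varphi$ be the analytic coordinate on $X$ that linearizes $f_1$. An invariant $q$ must equal $\lim\Sw f_1^n=\Sw\varphi$ on $\Lambda$. So $\Sw(\varphi f_j)=\Sw\varphi$ on the infinite set $\Lambda$, and hence on $X$. Thus $\varphi f_j\varphi^{-1}$ is M\"obius.

(b) For small $\rho$ the $f_j$ preserve the complex $\rho$-neighbourhood $V$ and the $2\rho$-neighbourhood $V'$ of $X$. Write $f_u-f_v=P/R$, where $P,R$ have degree at most $D\le C^n$ and $R$ has no zeros in $V'$. Bernstein's inequality gives $\sup_V|P|\le C^D\sup_X|P|$. Factoring $R$ gives $\sup_V|R|\le C^D\inf_V|R|$.
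\end{proof}

\begin{lem}[Non-concentration]\label{lem:nc}
Assume \textup{(A2)}. There is $\gamma\in(0,1]$ with the following property. Let $v\in\Ak^N$ have law $\mu$. Let $a$ be a word, $x\in X$, $t\in\R$, $r>0$, and let $(t_0,t_1,t_2)$ be a unit vector. Then each of the following events has probability at most $C(r^\gamma+2^{-\gamma N})$:
\begin{itemize}
\item[(a)] $|f_v(x)-t|\le r$;
\item[(b)] $|\Nl f_{av}(x)-t|\le r$;
\item[(c)] $|t_0+t_1\Sw f_v(x)+t_2(\Sw f_v)'(x)|\le r$;
\item[(d)] $\bigl|\log|f'_{av}(x)|-t\bigr|\le r$.
\end{itemize}
\end{lem}

\begin{proof}
We first claim that, for every $x\in X$, neither $\{\Sw_\tau(x)\}_\tau$ nor $\{\Nl_\tau(x)\}_\tau$ is a single point, and $\{(\Sw_\tau(x),\Sw_\tau'(x))\}_\tau$ lies on no line. By \eqref{eq:chain}, the set of $x$ where one of these three statements fails is closed and forward invariant. So if it is non-empty, it contains $\Lambda$.

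For the first statement this contradicts (A2). If all $\Nl_\tau$ agree on the perfect set $\Lambda$, then so do their derivatives, and so do the $\Sw_\tau$. This proves the second statement. If the third fails on $\Lambda$, the line has a finite slope $\ell(x)$ by the first statement. Locally $\ell=d'/d$, where $d$ is a difference $\Sw_\tau-\Sw_{\tau'}$, so $\ell$ is continuous. Since $(f_j')^2d\circ f_j$ is again such a difference, $\ell=2\Nl f_j+f_j'\,\ell\circ f_j$ on $\Lambda$. Iteration gives $\ell=2\Nl_\tau$ on $\Lambda$ for all $\tau$, which contradicts the second statement.

Now let $\xi_v$ be either $\Nl f_v$ or $(\Sw f_v,(\Sw f_v)')$. Then $\xi_{uv}(x)=\xi_v(x)+B_v(x)\xi_u(f_vx)$, with $\|B_v\|\le C\gamma_2^{|v|}$ and $\|B_v^{-1}\|\le C^{|v|}$. By the claim and compactness there are $N_0$ and $\rho>0$ with the following property. For each $x$ and each affine function $\ell$ with unit gradient, some $w\in\Ak^{N_0}$ has $|\ell(\xi_{uw}(x))|\ge\rho$ for all words $u$.

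Read $v$ from the right in blocks of length $N_0$. By (G1), whatever the previous blocks are, the $i$-th block forces $|\ell(\xi_{av}(x))|\ge\rho C^{-iN_0}$ with probability at least $c$. This proves (b) and (c); in (c), the event is empty if $r$ and $|(t_1,t_2)|$ are both small. For (a), read $v$ from the left and use two words of length $N_0$ with disjoint images.

For (d) we may assume $r\ge2^{-cN}$. Split $v=v'v''$ into halves. By (G1) we may treat them as independent. Let $\bar v'$ be an independent copy of $v'$, and put $F=\ln|f'_{av'}|-\ln|f'_{a\bar v'}|$. By Cauchy--Schwarz, the square of the probability in (d) is at most $C\,\Prob(|F(f_{v''}x)|\le r)$. Let $\rho=r^{\gamma/4}$. By (b), $\Prob(|F'(f_{v''}x)|\le\rho)\le C\rho^\gamma$. Since $|F''|\le C$, the set $\{|F|\le r,\ |F'|>\rho\}$ is covered by $C/\rho$ intervals of length $Cr/\rho$. By (a), it contains $f_{v''}x$ with probability at most $C\rho^{-1}(r/\rho)^\gamma\le Cr^{\gamma/2}$. Decreasing $\gamma$ gives (d).
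\end{proof}

We use the elementary properties of entropy freely, see \cite[Section 3]{Ho}. In particular, if $|Y-Y'|\le2^{L-s}$ for a random $L\ge0$, then $|H(Y;s)-H(Y';s)|\le C(1+\E L)$. We also quote two theorems. The first is a direct consequence of Hochman's inverse theorem \cite[Theorem 2.7]{Ho}.

\begin{thm}[Hochman]\label{thm:hochman}
Fix a bounded interval. For every $\eps>0$ and $l\in\N$ there is $\delta>0$ such that the following holds for large $M$. Let $\theta,\eta$ be probability measures on the interval with $H(\theta*\eta;M)<H(\eta;M)+\delta M$. Then, for all but $\eps M$ of the levels $0\le j<M$,
\[
H(\eta;j+l|j)\ge(1-\eps)l\qquad\text{or}\qquad H(\theta;j+l|j)\le\eps l .
\]
\end{thm}

The second is due to Bourgain \cite{Bo10}; this form follows from \cite[Proposition 3.2]{BD}.

\begin{thm}[Bourgain]\label{thm:bourgain}
For every $\gamma>0$ there are $d_0\in\N$ and $\gamma'>0$ with the following property. Let $|\xi|\ge1$. Let $\theta_1,\dots,\theta_{d_0}$ be measures on $[1/2,1]$ of mass at most $1$, with $\theta_j(B(x,r))\le C_0r^\gamma$ for all $x$ and all $r\ge|\xi|^{-1}$. Then
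\[
\Bigl|\int e^{i\xi x_1\cdots x_{d_0}}\,d\theta_1(x_1)\cdots d\theta_{d_0}(x_{d_0})\Bigr|\le C(C_0,\gamma)\,|\xi|^{-\gamma'} .
\]
\end{thm}

\section{The Schwarzian dimension}\label{sec:alpha}

In this section only (A1) is assumed. Put $L_t=-2\log|f'_{u_t}(\Pi\om)|$ and $T(s)=\min\{t:L_t\ge s\}$. The increments of $L_t$ lie between two positive constants. For a bounded stopping time $T$,
\begin{equation}\label{eq:selfsim}
Q=\Sw f_{u_T}(\Pi\om)+2^{-L_T}Q_T,
\end{equation}
where $Q_T$ has law $\eta_{\om^{(T)}}$ given $\Fk_T$. For integers $s\ge0$ and $M\ge1$ let
\[
Y_s=-\log\frac{\eta_\om(\Dk_{s+M}(Q))}{\eta_\om(\Dk_s(Q))},
\qquad\text{so that}\qquad \E_\om Y_s=H(\eta_\om;s+M|s).
\]
Cross-entropy is at least entropy. Hence, if $s$ is $\Fk_T$-measurable and $|L_T-s|\le2+2\log(1/\gamma_1)$, then \eqref{eq:selfsim} gives
\begin{equation}\label{eq:cross}
\E_\om[Y_s\mid\Fk_T]\ge H(\eta_{\om^{(T)}};M)-C_0\ge e(M)-C_0 .
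\end{equation}
The constant $C_0$ depends only on $\gamma_1$, $\gamma_2$ and the $C^3$ norms of the maps.

\begin{lem}\label{lem:alpha}
The limit defining $\alpha$ exists and equals $\sup_M(e(M)-C_0)/M$. Moreover, as $M\to\infty$,
\begin{gather}
\int H(\eta_\om;M)\,d\mu(\om)=\alpha M+o(M),\label{eq:mean}\\
\limsup_{T_0\to\infty}\frac1{T_0}\sum_{T<T_0}\int\E_\om Y_{\lfloor L_T\rfloor}\,d\mu(\om)\le\alpha M+o(M).\label{eq:cesaro}
\end{gather}
\end{lem}

\begin{proof}
Taking $T=T(s)$ in \eqref{eq:cross} gives
\begin{equation}\label{eq:window}
H(\eta_\om;s+M|s)\ge e(M)-C_0 .
\end{equation}
So $e(M)-C_0$ is superadditive, which proves the first assertion.

The number of $T<T_0$ with $\lfloor L_T\rfloor=s$ is bounded and $\Fk_{T(s+1)}$-measurable. It vanishes unless $s<S$, where $S=\lceil CT_0\rceil$. By \eqref{eq:cross},
\begin{align*}
\sum_{T<T_0}\E_\om\bigl[Y_{\lfloor L_T\rfloor}-e(M)+C_0\bigr]
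&\le C\sum_{s<S}\E_\om\bigl[Y_s-e(M)+C_0\bigr]\\
&\le C\bigl(M\,H(\eta_\om;S+M)-S(e(M)-C_0)\bigr).
\end{align*}
First choose $\om$, depending on $T_0$, with $H(\eta_\om;S+M)\le\alpha(S+M)+C$. Divide by $T_0$ and let $T_0\to\infty$. The right side is then at most $C(\alpha M-e(M)+C_0)=o(M)$. On the left, use the first inequality of \eqref{eq:cross}. The map $\om\mapsto\eta_\om$ is weakly continuous. Also, $H(\,\cdot\,;M)$ is within $O(1)$ of a weakly continuous function, namely its average over translations of the partition. So (G3) gives \eqref{eq:mean}. Now integrate the same inequality with respect to $\mu$ and use \eqref{eq:mean} on the right. This gives \eqref{eq:cesaro}.
\end{proof}

\begin{prop}\label{prop:open}
Let $\Phi_i\to\Phi$ in $C^3$. Suppose that the potentials of $\mu_i$ converge uniformly to that of $\mu$, with a common H\"older bound. Then $\liminf\alpha(\Phi_i,\mu_i)\ge\alpha(\Phi,\mu)$.
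\end{prop}

\begin{proof}
The leading eigenfunctions of the transfer operators converge uniformly, by compactness and uniqueness. Hence so do the functions $g$, and the measures $\eta_\om$ converge weakly, uniformly in $\om$. Therefore $\liminf e_i(M)\ge e(M)-C$ with an absolute constant $C$. Now apply the first assertion of Lemma \ref{lem:alpha}.
\end{proof}

The next proposition is the only way in which $\alpha>1/2$ is used, apart from (A2).

\begin{prop}\label{prop:sep}
If $\alpha>1/2$, there are $\delta\in(0,\chi)$, $y\in X$ and sets $G_n\subset\Ak^n$ such that, for large $n$, $\mu(G_n)\ge1-2^{-cn}$ and
\[
\mu\bigl\{u'\in G_n:|\Sw f_{u'}(y)-\Sw f_u(y)|\le2^{-2\chi n}\bigr\}\le2^{-(\chi+\delta)n}\qquad\text{for all }u\in G_n .
\]
\end{prop}

\begin{proof}
Fix $\om$ and let $y=\Pi\om$. Choose $\alpha'<\alpha$ and $\chi'<\chi$ with $2\alpha'\chi'>\chi$, and then a large $M$. For a large constant $R$ the intervals
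\[
I_j=\Sw f_{u_{T(jM)}}(y)+2^{-L_{T(jM)}}[-R,R]
\]
are nested, and $I_j$ contains the $c2^{-jM}$-neighbourhood of $\Sw f_{u_t}(y)$ for all $t\ge T(jM)$. Put
\[
Z_j=\min\bigl\{M,\log\bigl(\eta_\om(I_j)/\eta_\om(I_{j+1})\bigr)\bigr\}\ge0 .
\]
For $D\in\Dk_{(j+1)M}$ meeting $I_j$, let $a(D)=2^{-M}+\eta_\om(D^*\cap I_j)/\eta_\om(I_j)$, where $D^*$ is the $C|D|$-neighbourhood of $D$. Then $\sum_Da(D)\le C$ and $Z_j\ge-\log a(\Dk_{(j+1)M}(Q))$. As in \eqref{eq:cross},
\[
\E_\om[Z_j\mid\Fk_{T(jM)}]\ge e(M)-C\ge\alpha'M+1 .
\]
By Azuma's inequality, $\eta_\om(I_j)\le2^{-\alpha'jM}$ outside an event of probability exponentially small in $j$.

Take $j=\lfloor2\chi'n/M\rfloor$. Let $G_n$ consist of the values of $u_n$ for which $L_n\ge(\chi+\chi')n$ and this bound holds. By (G1) and (G3), its complement has exponentially small measure. If $u,u'$ are as in the statement, every value of $Q$ that continues $u'$ lies in the interval $I_j$ determined by $u$. So the measure in question is at most $C2^{-\alpha'jM}$.
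\end{proof}

\section{Proof of Theorem \ref{thm:formula}}\label{sec:formula}

We have $L_n/n\to2\chi$ in $L^1$ for the stationary chain. So \eqref{eq:selfsim} gives $\int H(\eta_\om;2\chi n)\,d\mu\le H(f_{\om|n})+o(n)$, and the upper bound follows. For the lower bound we assume that
\[
\alpha<1\qquad\text{and}\qquad\delta:=h_\Phi-2\chi\alpha>0,
\]
and derive a contradiction. The first inequality limits the entropy of certain perturbations of $\om$. From the second we construct a perturbation that exceeds this limit.

\subsection{Small perturbations carry no entropy}

\begin{prop}\label{prop:coupling}
Let $\alpha<1$. Suppose that, for a sequence of integers $M\to\infty$, we have an integer $U$, random $\om,\wt\om\in\Om$, each of law $\mu$, and a random $D\in[-3,3]$, such that:
\begin{itemize}
\item[(i)] $\om|M=\wt\om|M$ and $\sigma^U\om=\sigma^U\wt\om$;
\item[(ii)] $|\Pi\om-\Pi\wt\om|\le2^{-M}$ and $|f'_{\wt\om|U}(y)^2/f'_{\om|U}(y)^2-1|\le2^{-M}$, where $y=\Pi\sigma^U\om$;
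\item[(iii)] with probability $1-o(1)$, $D$ is within $2^{-M}$ of
\[
\Delta=\bigl(\Sw f_{\wt\om|U}(y)-\Sw f_{\om|U}(y)\bigr)/f'_{\om|U}(y)^2 .
\]
\end{itemize}
Let $\theta_\om$ be the law of $D$ given $\om$. Then $\E H(\theta_\om;M)=o(M)$.
\end{prop}

\begin{proof}
We first show that for each $c_1>0$ there is $c_2>0$ such that, for large $M$, all $\om$ and all $\theta$ on $[-3,3]$,
\begin{equation}\label{eq:growth}
H(\theta;M)\ge c_1M\quad\Longrightarrow\quad H(\theta*\eta_\om;M)\ge(\alpha+c_2)M .
\end{equation}
Take $\eps$ small and $l$ with $e(l)-C_0\ge(\alpha-\eps)l$. If the hypothesis of Theorem \ref{thm:hochman} fails, then \eqref{eq:growth} holds. Otherwise recall that $H(\,\cdot\,;M)=\frac1l\sum_{j<M}H(\,\cdot\,;j+l|j)+O(l)$. So at least $(c_1-3\eps)M$ levels satisfy $H(\eta_\om;j+l|j)\ge(1-\eps)l$. By \eqref{eq:window},
\[
H(\eta_\om;M)\ge\bigl(\alpha-\eps+(c_1-3\eps)(1-\alpha)\bigr)M-O(l).
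\]
Since always $H(\theta*\eta_\om;M)\ge H(\eta_\om;M)-C$, this proves \eqref{eq:growth}.

If the proposition fails, then along a subsequence $\E H(\theta_\om*\eta_\om;M)\ge(\alpha+c)M$. Fix $T\ge U$ and put $y_T=\Pi\sigma^T\om$. Regard $\wt\om$ as the state at time $T$ of the stationary chain started at $\sigma^T\om$, and continue the chain. Its limit is
\[
Q=\Sw f_{\wt\om|T}(y_T)+f'_{\wt\om|T}(y_T)^2\,\wt Q,
\]
where $\wt Q$ has conditional law $\eta_{\wt\om}$. By (i), (ii) and (G2), we can construct $Q^\circ$, with law $\eta_\om$ given $(\om,\wt\om,D)$, such that $|\wt Q-Q^\circ|\le C2^{-M}$ with probability $1-o(1)$. So, on an event $E$ of probability $1-o(1)$,
\[
Q=\Sw f_{\om|T}(y_T)+f'_{\om|T}(y_T)^2\bigl(D+Q^\circ+O(2^{-M})\bigr).
\]
Given $\om$, the integer $\lfloor L_T\rfloor$ takes at most three values. Condition on $\om$, on $\lfloor L_T\rfloor$ and on whether $E$ holds, and bound cross-entropy below by entropy. This gives
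\[
\E Y_{\lfloor L_T\rfloor}\ge\E H(\theta_\om*\eta_\om;M)-o(M),
\]
uniformly in $T\ge U$, which contradicts \eqref{eq:cesaro}.
\end{proof}

\subsection{The information hidden in a block}
Put $B_0=\lceil2/\gamma\rceil+3$. We choose integers $B_1\ll B_2\ll B_3\ll\ell_0$, and then a small $\eps>0$. The integer $n$ tends to infinity along the sequence in (A3), and
\[
k=\lfloor\eps n\rfloor,\qquad M=B_2k,\qquad n_1=B_3k,\qquad n_2=K'n,
\]
where $K'$ is a large integer fixed in Lemma \ref{lem:good}. In the rest of this section, $C$ and $c$ do not depend on $B_1,B_2,B_3,\ell_0,\eps$. Our choices ensure that
\begin{equation}\label{eq:errors}
\gamma_2^{n_1},\ 2^{-n_1},\ \gamma_2^{n_2},\ 2^{-\ell_0k},\ 2^{-n}\ \le\ 2^{-2M}.
\end{equation}

Consider a word $awb$ of law $\mu$, with $|a|=n_1$, $|w|=n$ and $|b|=n_2$. Put $x_b=f_b(x_0)$ and $\pi_b(w)=\mu[wb]/\mu[b]$. With $\beta=\beta(w)=\lfloor-2\log|f_w'(x_b)|\rfloor$, define
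\[
J(w;x)=\bigl(\beta,\ 2^\beta\Sw f_w(x),\ 2^\beta f_w'(x)^2,\ f_w(x)\bigr)\in\R^4,\qquad J(w)=J(w;x_b).
\]
We write the coordinates as $(\beta,J_1,J_2,J_3)$ and use the maximum norm.

Call $b$ \emph{good} if two conditions hold. First, $J(w)=J(w')$ implies $f_w=f_{w'}$. Second, whenever $\beta(w)=\beta(w')$ and $x\in f_b(X)$,
\begin{equation}\label{eq:good}
\bigl|\bigl(J(w';x)-J(w;x)\bigr)-\bigl(J(w')-J(w)\bigr)\bigr|\le2^{-n}|J(w')-J(w)| .
\end{equation}
The following lemma is the only place where (A3) is used.

\begin{lem}\label{lem:good}
If $K'$ is large, then $b$ is good with probability $1-o(1)$.
\end{lem}

\begin{proof}
Let $Z=f_w-f_{w'}\not\equiv0$. Map $V$ conformally onto a disc, and apply Jensen's formula and the Borel--Carath\'eodory inequality. By (A3), there is a set $E_Z$ of at most $CK^n$ zeros such that, on a fixed complex neighbourhood of $X$,
\[
|Z'(z)/Z(z)|\le CK^n\bigl(1+\operatorname{dist}(z,E_Z)^{-1}\bigr).
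\]
If $K_1$ is large, Lemma \ref{lem:nc}(a) shows that, with probability $1-o(1)$, the point $x_b$ is at distance at least $2^{-K_1n}$ from all of the at most $m^{2n}$ sets $E_Z$. Then $|Z|\asymp|Z(x_b)|\ne0$ on a disc of radius $2^{-Cn}$ about $x_b$. Cauchy's estimates give $|Z^{(i)}|\le2^{Cn}|Z(x_b)|$ on $f_b(X)$ for $i\le4$.

The derivative $\partial_xJ(w;x)$ is a $2^{Cn}$-Lipschitz function of the $4$-jet of $f_w$ at $x$. So the left side of \eqref{eq:good} is at most $2^{Cn}\gamma_2^{n_2}|Z(x_b)|$, with $C$ independent of $K'$. Finally, $|Z(x_b)|\le|J(w')-J(w)|$.
\end{proof}

Let $P_\ell=\pi_b\{w':|J(w')-J(w)|\le2^{-\ell k}\}$, and let $P_\infty$ be its limit as $\ell\to\infty$. We claim that
\begin{equation}\label{eq:hidden}
\E\bigl[1_{\{b\text{ good}\}}\log(P_{\ell_0+1}/P_\infty)\bigr]\ge\delta n/2 .
\end{equation}
By (G1), the mutual information between $w$ and all the letters following it is bounded. With Lemma \ref{lem:good} this gives $\E[1_{\{b\text{ good}\}}\log(1/P_\infty)]\ge h_\Phi n-o(n)$.

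On the other hand, $\E\log(1/P_{\ell_0+1})$ is at most the entropy, given $b$, of the dyadic cube of side $2^{-(\ell_0+1)k}$ containing $J(w)$. The coordinates $J_2,J_3$ are bounded, and $\E|\beta-2\chi n|=o(n)$. So this entropy is at most $3(\ell_0+1)k+o(n)$ plus the entropy of $\Sw f_w(x_b)$ at level $2\chi n$, given the sequence $\om$ that follows $w$. Now $\Sw f_w(x_b)$ is within $C(\gamma_2^{n_2}+2^{-\beta})$ of a variable of law $\eta_\om$. By \eqref{eq:mean}, the last entropy is at most $2\chi\alpha n+o(n)$. This proves \eqref{eq:hidden} for small $\eps$.

We next measure how much of this information is seen by the number
\[
z(w)=2^\beta\Sw f_{aw}(x_b)=J_1+J_2\,\Sw f_a(J_3).
\]
Let $\zeta$ be uniform in $[0,1)^4$ and independent of the letters. The grids $\zeta+2^{-\ell k}\Z^4$ define nested partitions into cubes. Let $\Ck_\ell(w)$ be the set of $w'$ such that $J(w')$ and $J(w)$ lie in the same cube of level $\ell$. Put
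\[
\Ck^0_\ell(w)=\{w'\in\Ck_\ell(w):|z(w')-z(w)|\le2^{-(\ell+B_0)k}\},\qquad
r_\ell=\frac{\pi_b(\Ck_\ell^0(w))}{\pi_b(\Ck_\ell(w))}.
\]
If $b$ is not good or $\ell<\ell_0$, we put $\Ck^0_\ell(w)=\Ck_\ell(w)$ instead, so that $r_\ell=1$. Define
\[
I_\ell=I_\ell(a,w,b)=-\log\bigl(2^{-k}+(1-2^{-k})r_\ell\bigr).
\]
Then $c(1-r_\ell)\le I_\ell\le\min\{k,\log(1/r_\ell)\}$.

\begin{lem}\label{lem:info}
We have $\sum_\ell I_\ell\le Cn$ pointwise, and $\E\sum_\ell I_\ell\ge ck$.
\end{lem}

\begin{proof}
Since $z$ is a Lipschitz function of $J$, we have $\Ck_\ell^0(w)\supset\Ck_{\ell+B_0+1}(w)$. The first bound follows by telescoping, because $\pi_b(w)\ge2^{-Cn}$.

Fix $w$, a good $b$ and $\ell\ge\ell_0$. With probability at least $1/2$ in $\zeta$, the cube of level $\ell$ about $J(w)$ contains the ball of radius $2^{-(\ell+1)k}$ about $J(w)$. Fix such a $\zeta$. Let $w'\in\Ck_\ell(w)$, and suppose that $d=J(w')-J(w)$ has $|d|>2^{-(\ell+2)k}$. Then
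\[
z(w')-z(w)=d_1+d_2\,\Sw f_a(J_3)+J_2d_3\,(\Sw f_a)'(J_3)+O(|d|^2),\qquad J_2\asymp1 .
\]
By Lemma \ref{lem:nc}(c) and (G1), the probability in $a$ that $w'\in\Ck^0_\ell(w)$ is at most $2^{-k}$. So $\E_ar_\ell\le q+(1-q)2^{-k}$, where $q=P_{\ell+2}/P_{\ell+1}$. By Jensen's inequality,
\[
\E_aI_\ell\ge-\log\bigl(2^{1-k}+(1-2^{1-k})q\bigr).
\]
The right side is a concave function of $\log(1/q)\in[0,Cn]$. It vanishes at $0$ and is at least $k-2$ at $Cn$. Hence it is at least $c(k/n)\log(1/q)$. Sum over $\ell\ge\ell_0$ and use \eqref{eq:hidden}.
\end{proof}

\subsection{Resampling many blocks}
We have no upper bound on the levels $\ell$ at which the information appears. We therefore use each block at the level that matches its position in $\om$.

Let $P=2n_1+n+n_2$. Choose a residue class modulo $P$ uniformly at random. Retain each of its elements $p\ge2n_1$ independently with probability $k/n$, and call the resulting set $\Pk$. Let $\om$ have law $\mu$, independently of $\Pk$ and $\zeta$. For $p\ge2n_1$ write
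\[
\om_{p-2n_1+1}\dots\om_{p+n+n_2}=v_p\,a_p\,w_p\,b_p,\qquad |v_p|=|a_p|=n_1,\quad|w_p|=n,\quad|b_p|=n_2 .
\]
These stretches are disjoint for distinct $p\in\Pk$. The \emph{level} of $p$ is
\[
\ell_p=\bigl\lfloor-2\log|f'_{\om|p}(x_0)|/k\bigr\rfloor+2 .
\]
Distinct elements of $\Pk$ have distinct levels. Since $\ell_0\gg B_3$, the inequality $\ell_p\ge\ell_0-1$ forces $p\ge2n_1$. Put
\[
\Sigma(\om)=\sum_{p\in\Pk}I_{\ell_p}(a_p,w_p,b_p),\qquad
\Sigma^+(\om)=\sum_{p\in\Pk}\ \sum_{|\ell-\ell_p|\le1}I_\ell(a_p,w_p,b_p).
\]

\begin{lem}\label{lem:moments}
There is $c_*>0$, independent of $n$, such that
\[
c_*n\le\E\Sigma\le Ck,\qquad \E\Sigma^+\le C\,\E\Sigma,\qquad \E(\Sigma^+)^2\le Ck\,\E\Sigma .
\]
\end{lem}

\begin{proof}
Pass to the two-sided extension of $\mu$. By stationarity, we may keep the block $awb$ in a fixed place and let $p$ count the letters to the left of $w$. As $p$ grows, $\ell_p$ takes each value $\ell\ge2$ exactly $\asymp k$ times. So both $\E\Sigma$ and $\E\Sigma^+$ are $\asymp\frac k{nP}\,k\,\E\sum_\ell I_\ell$. Lemma \ref{lem:info} gives the first two assertions.

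The diagonal terms of $\E(\Sigma^+)^2$ contribute at most $3k\,\E\Sigma^+$. For the other terms, condition on $\zeta$, on $p\in\Pk$ and on $\om|(p+n+n_2)$. For $p'=p+jP$ with $j\ge1$, let $R_j=-2\log|f'_{\om|(p'-n_1)}(x_0)|$. Then $R_{j+1}-R_j\ge k$. By (G1) and bounded distortion, the conditional expectation of the term at $p'$ is at most $C(k/n)\,\E\bar I(R_j)$, where
\[
\bar I(R)=\E_{a,w,b}\sum_{\ell:\ |\ell k-R+2\log|f_a'(x_0)||\le5k}I_\ell(a,w,b).
\]
For any $k$-separated sequence $(R_j)$, Lemma \ref{lem:info} gives $\sum_j\bar I(R_j)\le Cn$. So the terms with $p'>p$ have total conditional expectation at most $Ck$.
\end{proof}

For fixed $n$ there are finitely many points $J(w)$. Hence $r_\ell\equiv1$ for all large $\ell$, and only boundedly many $p$ matter. We visit these $p\in\Pk$ in \emph{decreasing} order and update the block $w_p$ as follows:
\begin{itemize}
\item draw $w'$ from the conditional $\mu$-law of the block, given all the other current letters and given $w'\in\Ck_{\ell_p}(w_p)$;
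\item replace $w_p$ by $w'$ if $w'\notin\Ck^0_{\ell_p}(w_p)$, and keep $w_p$ otherwise.
\end{itemize}
Call the output $\wt\om$, and its blocks $\wt w_p$. When $p$ is visited, the letters that determine $\ell_p$ have not yet been changed, and they lie outside the block. The relation $w'\in\Ck_\ell^0(w)$ is symmetric. So each update is reversible with respect to $\mu$. Hence, given $\Pk$ and $\zeta$, all the intermediate sequences and $\wt\om$ have law $\mu$.

By (G1), whatever happened before, the block at $p$ is changed to $w'$ with probability at most $q_{p,\ell_p}(w')$, where
\begin{equation}\label{eq:q}
q_{p,\ell}(w')=C\,\frac{\pi_{b_p}(w')}{\pi_{b_p}(\Ck_\ell(w_p))}\,1_{\Ck_\ell(w_p)\setminus\Ck_\ell^0(w_p)}(w'),\qquad
\sum_{w'}q_{p,\ell}(w')\le CI_\ell(a_p,w_p,b_p).
\end{equation}
Call the output \emph{small} if at most $2^{k/2}$ blocks were changed. By Markov's inequality this has probability $1-o(1)$.

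We now check the hypotheses of Proposition \ref{prop:coupling}. Condition (i) is clear for large $U$. By \eqref{eq:good}, a change at $p$ moves the projection by $O(2^{-\ell_pk})$. It multiplies the squared derivative of any prefix containing $w_pb_p$ by $1+O(2^{-\ell_pk})$. These errors add up to $O(2^{-\ell_0k})$. This proves (ii). It also shows that the levels computed from $\wt\om$ and from $\om$ differ by at most $1$.

For (iii), let $z_p$ be the function $z$ formed with $a_p$ and $b_p$, and put
\[
\lambda_p=2^{-\beta(w_p)}f'_{\om|(p+n)}(x_{b_p})^{-2},\qquad\text{so that}\qquad c2^{-2k}\le\lambda_p2^{-\ell_pk}\le C2^{-k}.
\]
Let $u=\om|p$, and let $x\in f_{b_p}(X)$ be the projection of the current sequence after the block. By \eqref{eq:chain} and \eqref{eq:errors}, a change at $p$ contributes
\[
\bigl(1+O(2^{-2M})\bigr)\,\lambda_p\,2^{\beta}\bigl(\Sw f_{u\wt w_p}(x)-\Sw f_{uw_p}(x)\bigr)
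\]
to $\Delta$. We have $\|\Sw f_u-\Sw f_{a_p}\|_{C^1}\le C\gamma_2^{n_1}$. Together with \eqref{eq:good}, this shows that the contribution equals
\[
\lambda_p\bigl(z_p(\wt w_p)-z_p(w_p)\bigr)+O(2^{-k-2M}).
\]
The main term here is $O(2^{-k})$. So (iii) holds for
\[
D=D(\wt\om)=\sum_{p\in\Pk}\lambda_p\bigl(z_p(\wt w_p)-z_p(w_p)\bigr)\in[-1,1]\qquad\text{if $\wt\om$ is small},
\]
and $D=3$ otherwise.

\subsection{The contributions do not cancel}
Given $(\om,\Pk,\zeta)$, let $\wh\om$ be a second, independent output. We say that the two outputs are \emph{close} if $\wh w_p\in\Ck^0_{\ell_p}(\wt w_p)$ for all $p\in\Pk$. Put
\[
\wt\Sigma=\sum_{p\in\Pk}I_{\ell_p}(a_p,\wt w_p,b_p),
\]
with the levels of $\om$. We claim that
\begin{equation}\label{eq:close}
\Prob(\text{close}\mid\om,\Pk,\zeta,\wt\om)\le2^{-c\wt\Sigma}.
\end{equation}
Indeed, at the step $p$ of the second run, closeness requires the word that is drawn to lie in $\Ck^0_{\ell_p}(\wt w_p)$. This is true both when $\wt w_p=w_p$ and when $\wt w_p\ne w_p$. Let $r$ be the ratio $r_{\ell_p}$ of $\wt w_p$. By (G1), the odds against this event are at least $c(1-r)/r$, with $c\le1$. So its probability is at most $(1+c(1/r-1))^{-1}\le r^c$, and \eqref{eq:close} follows.

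Let $\mathcal G$ be the event $\Sigma^+(\om)\le B_1k$.

\begin{lem}\label{lem:collision}
The probability that $\mathcal G$ holds, the outputs are small and not close, and $|D(\wt\om)-D(\wh\om)|\le2^{-M}$, is at most $2^{-2k}$.
\end{lem}

\begin{proof}
Put $d_p=\lambda_p(z_p(\wt w_p)-z_p(\wh w_p))$. On the event in question, some $|d_p|\ge c2^{-(B_0+2)k}$. So there is a position $p_*$, changed in at least one output, such that
\begin{equation}\label{eq:collide}
\Bigl|\sum_{p\ge p_*}d_p\Bigr|\ge c2^{-(B_0+2)k},\qquad\Bigl|\sum_pd_p\Bigr|\le2^{-M}.
\end{equation}
Fix $p_*$. Condition on $\Pk$, $\zeta$ and all the letters of $\om$ outside $v=v_{p_*}$. Let $t(v)=f'_{\om|p_*}(x_0)^{-2}$. Divide the words $v$ into at most $Cn$ groups according to $\lfloor\log t(v)\rfloor$. Within a group, every level $\ell_p$ varies by at most $1$.

Consider a group containing a word $v^\circ$ for which $\mathcal G$ holds. Let $q_p^+=\sum_{|\ell-\ell_p(v^\circ)|\le1}q_{p,\ell}$, and let $|q_p^+|$ be its total mass. Then $q_p^+$ does not depend on $v$, and it bounds $q_{p,\ell_p}$ throughout the group. By \eqref{eq:q}, $\sum_p|q_p^+|\le CB_1k$.

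An output is determined by its list of changes. Its probability is at most the product of the numbers $q_p^+(\wt w_p)$ over this list. Sum these products over the pairs of lists in which $p_*$ occurs. The result is at most
\begin{equation}\label{eq:lists}
2|q^+_{p_*}|\prod_p(1+|q_p^+|)^2\le|q^+_{p_*}|\,2^{CB_1k}.
\end{equation}

Now fix a pair of lists. For $p<p_*$, the number $d_p$ does not depend on $v$. For $p\ge p_*$, the chain rule gives $\lambda_p=t(v)\lambda_p'(1+O(\gamma_2^{n_1}))$ with $\lambda_p'$ independent of $v$. The reason is that the derivative of the prefix ending with $v$ is always evaluated in $f_{a_{p_*}}(X)$. So for small outputs \eqref{eq:collide} implies
\[
|E_1+t(v)E_2|\le2^{1-M},\qquad|t(v)E_2|\ge c2^{-(B_0+2)k},
\]
where $E_1,E_2$ do not depend on $v$. This confines $\log t(v)$ to an interval of length $C2^{(B_0+2)k-M}$. By Lemma \ref{lem:nc}(d) and (G1), the probability of this is at most $C2^{-\gamma(B_2-B_0-2)k}$.

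It remains to sum \eqref{eq:lists} over the groups and over $p_*$. We have
\[
|q^+_{p_*}|\le C\sum_{|\ell-\ell_{p_*}|\le n}I_\ell(a_{p_*},w_{p_*},b_{p_*}).
\]
By the stationarity argument of Lemma \ref{lem:moments}, the expectations of these quantities sum to at most $Cn^3$. So the probability in the lemma is at most $Cn^42^{CB_1k-\gamma(B_2-B_0-2)k}$. This is less than $2^{-2k}$, because $B_2\gg B_1$.
\end{proof}

We can now finish the proof. By \eqref{eq:close}, Lemma \ref{lem:collision} and Markov's inequality,
\[
\Prob\bigl(|D(\wh\om)-D(\wt\om)|\le2^{-M}\bigm|\om,\Pk,\zeta,\wt\om\bigr)\le2^{-c\wt\Sigma}+2^{-k}
\]
on $\mathcal G$, outside an event of probability $o(1)$. Therefore, by concavity of entropy,
\begin{equation}\label{eq:final}
\E H(\theta_\om;M)\ge\E\bigl[1_{\mathcal G}\min\{c\wt\Sigma,k\}\bigr]-o(n).
\end{equation}
The sequence obtained just after the update at $p$ has law $\mu$ and begins with $\om|p$. Hence $\E\wt\Sigma=\E\Sigma$. Also $\wt\Sigma\le\Sigma^+(\wt\om)$, so $\E\wt\Sigma^2\le Ck\,\E\Sigma$. For a large constant $C_1$ we get
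\[
\E\bigl[1_{\mathcal G}\min\{\wt\Sigma,C_1k\}\bigr]\ge\E\Sigma-\frac{\E\wt\Sigma^2}{C_1k}-C_1k\,\frac{\E\Sigma^+}{B_1k}\ge\frac14\E\Sigma\ge\frac{c_*n}4,
\]
provided that $B_1$ is large. So the right side of \eqref{eq:final} is at least a fixed positive multiple of $M$. This contradicts Proposition \ref{prop:coupling}, and Theorem \ref{thm:formula} is proved. \qed

\section{High-frequency estimates}\label{sec:freq}

In this section we assume (A1) and $\alpha>1/2$. After extending the maps and enlarging $X$ slightly, we may suppose that all $f_j(X)$ lie in the interior of a compact interval $X'\subset\operatorname{int}X$.

Let $\varphi$ be a smooth probability density, supported in $[-2,2]$ and positive on $[-1,1]$. Put $\varphi_r(x)=\varphi(x/r)/r$ and $\psi_s=\varphi_{2^{-s}}-\varphi_{2^{1-s}}$. Call $\kappa\in(0,1]$ \emph{admissible} if there is $c>0$ such that the sets
\[
E_\rho=\{x:\nu(B(x,\rho))>\rho^{1-\kappa}\}
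\]
satisfy $\nu(E_\rho)\le\rho^c$ for all small $\rho$. Clearly $\kappa=1$ is admissible.

\begin{prop}\label{prop:gain}
There is $c_0>0$ with the following property. If $\kappa$ is admissible, then for some $c>0$ and all large integers $s$,
\[
\nu*\psi_s=G_s+H_s,\qquad\|G_s\|_2^2\le2^{(\kappa-c_0)s},\qquad\|H_s\|_1\le2^{-cs}.
\]
\end{prop}

\subsection{Commutators}
For an increasing diffeomorphism $g$ of $\R$ put $U_gF=\sqrt{(g^{-1})'}\,F\circ g^{-1}$. This is an orthogonal representation on the real space $L^2(\R)$.

\begin{lem}\label{lem:comm}
Let $(v,g)$ be a random pair taking finitely many values, where $g$ is a diffeomorphism. Suppose that $T=\E U_g$ is self-adjoint and non-negative. Let $(v_j,g_j,\bar g_j)$, $0\le j\le d$, be independent triples, in which $v_j$ is a copy of $v$ and $g_j,\bar g_j$ are independent samples of $g$ given $v=v_j$. Define
\[
\Gamma_0=g_0,\qquad\Gamma_j=(\bar g_j^{-1}\Gamma_{j-1}\bar g_j)^{-1}(g_j^{-1}\Gamma_{j-1}g_j).
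\]
Then $\langle TF,F\rangle^{(2d+1)2^d}\le\E\langle U_{\Gamma_d}F,F\rangle$ whenever $\|F\|_2\le1$.
\end{lem}

\begin{proof}
Put $F_j=U_{g_{j+1}}\cdots U_{g_d}F$ and $M_j=\E\langle U_{\Gamma_j}F_j,F_j\rangle$. By convexity of the quadratic form of $T$, and then by the spectral theorem,
\[
M_0=\E\langle TF_0,F_0\rangle\ge\langle T^{2d+1}F,F\rangle\ge\langle TF,F\rangle^{2d+1}.
\]
Next, $M_{j-1}=\E\langle U_{g_j^{-1}\Gamma_{j-1}g_j}F_j,F_j\rangle$. Average first over $g_j$, given $v_j$, $\Gamma_{j-1}$ and $F_j$. By Cauchy--Schwarz,
\[
M_{j-1}^2\le\E\bigl\|\E_{g_j|v_j}U_{g_j^{-1}\Gamma_{j-1}g_j}F_j\bigr\|_2^2=M_j.\qedhere
\]
\end{proof}

Write $[A,Y]=A'Y-AY'$. Let $\Gamma=\id+A$, $g=\id+Y$ and $\bar g=\id+\bar Y$. Suppose that $A=O(\eps_1)$ and $Y,\bar Y=O(\eps_2)$ in $C^{r+2}$, with $\eps_1,\eps_2$ small. Writing $g^{-1}\Gamma g=\id+E$, we have $E+Y(\id+E)=Y+A(\id+Y)$. Taylor's formula gives $E=A+[A,Y]+O(\eps_1\eps_2(\eps_1+\eps_2))$ in $C^r$. Hence, in $C^r$,
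\begin{equation}\label{eq:bracket}
(\bar g^{-1}\Gamma\bar g)^{-1}(g^{-1}\Gamma g)=\id+[A,Y-\bar Y]+O\bigl(\eps_1\eps_2(\eps_1+\eps_2)\bigr).
\end{equation}

\subsection{Classes of nearly coincident compositions}
We begin the proof of Proposition \ref{prop:gain} by fixing parameters. Let $\delta$ and $G_n$ be as in Proposition \ref{prop:sep}. The integers $J$ and $d$ below are constants. All the other parameters are asymptotic to positive multiples of $n$. We choose, in this order:
\begin{itemize}
\item $\ell=\lfloor\delta n/(8\log m)\rfloor$, decreasing $\delta$ if necessary so that $\ell<n$;
\item $J\ge4$ with $\gamma_2^{\ell(J-1)}\le2^{-5\chi n}$, and $t_0=\lfloor\delta n/(8J)\rfloor$;
\item $d\ge d_0$ with $dt_0\ge40\chi n$, where $d_0$ is given by Theorem \ref{thm:bourgain} for the exponent $\gamma$ of Lemma \ref{lem:nc};
\item the largest $N$ with $\gamma_1^N\ge2^{-t_0/8}$, and $\varrho=\gamma_2^N$;
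\item the largest $W$ with $2W\le N$ and $2^{-2W}\ge\varrho$, and $k=\lfloor W/(20d)\rfloor$;
\item $k_0\le k/100$, to be fixed last.
\end{itemize}
Given $s$, we choose $n$ with $s\le dt_0/2\le s+C$. We call a set of words, or an error in total variation, \emph{negligible} if it has size $O(2^{-cn})$. This $c$ may depend on $\kappa$ and on $k_0/n$.

Write $u\in\Ak^n$ as $u=\bar ub$ with $|b|=\ell$, and now let $\beta=\lfloor-\log|f_u'(x_0)|\rfloor$. Put $\zeta_b=(f_b-f_b(x_0))/f_b'(x_0)$. Expanding $f_{\bar u}$ at $f_b(x_0)$ gives a polynomial $P_u$ of degree less than $J$ such that
\begin{equation}\label{eq:taylor}
\|2^\beta f_u-P_u\circ\zeta_b\|_{C^r}\le C_r2^{-5\chi n}\qquad\text{for every }r .
\end{equation}
The constant term of $P_u$ is $O(2^\beta)$, and its other coefficients are bounded.

We keep only the words $u\in G_n$ with $\beta\le(\chi+\delta/8)n$. A \emph{cell of level $t$} is a set of such words having the same $b$, the same $\beta$, and coefficient vectors in the same dyadic cube of side $2^{-t}$. There are at most $Cn2^{(\chi+3\delta/8)n}$ cells of level $t_0$. So, outside a negligible set, the cell of level $t_0$ containing $u$ has measure at least $2^{-(\chi+\delta/2)n}$. By \eqref{eq:taylor} and Proposition \ref{prop:sep}, cells of level at least $3\chi n$ have measure at most $2^{-(\chi+\delta)n}$.

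Hence, for each remaining $u$, there is a first $t\in t_0+k\Z$, with $t_0\le t\le3\chi n$, such that the measure of the cell of $u$ drops by a factor of at least $2^{\delta'k}$ between the levels $t$ and $t+k$. Here $\delta'=\delta/(8\chi)$. A \emph{class} $\Ck$ consists of the words in one cell of level $t$ that select this $t$. We discard the classes whose measure is less than $2^{-\delta'k/2}$ times that of their cell. Their union is negligible.

In a remaining class, give $u$ the conditional law $\mu(\,\cdot\,|\Ck)$. Then every cell of level $t+k$ has probability at most $2^{-\delta'k/2}$. So for independent $u,u'\in\Ck$,
\begin{equation}\label{eq:polysep}
\Prob\bigl(\|P_u-P_{u'}\|\le2^{-t-k}\bigr)\le C2^{-\delta'k/2},
\end{equation}
where the norm is the largest absolute value of a coefficient. Fix $u_\circ\in\Ck$ and write $f_{u_\circ}^{-1}f_u=\id+Z_u$ on $X'$. By \eqref{eq:taylor} and bounded distortion,
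\begin{equation}\label{eq:Z}
\|Z_u\|_{C^r}\le C_r2^{-t},\qquad|Z_u-Z_{u'}|\asymp2^\beta|f_u-f_{u'}| .
\end{equation}

\subsection{Decomposition of the measure}
For a class with data $(b,\beta,t)$ put
\[
\vartheta=\frac{s-\beta-t-W}d\in\Bigl[\frac{t_0}4,\frac{t_0}2\Bigr],\qquad
\eps=2^{-\vartheta},\qquad\lambda=t-2\chi N-\vartheta\ge\frac{t_0}4 .
\]
We read the letters that follow $u$ as three words $a,v,w$.

The word $a$ is the shortest one with $|f_a'(x_0)|\le2^{-\lambda}$. Put $z_u=Z_u(f_a(x_0))$. For a polynomial $P\ne0$ of degree less than $J$, the part of a bounded interval where $|P|\le C2^{-k}\|P\|$ is covered by $J$ intervals of length $C2^{-k/J}$. Combine this with \eqref{eq:taylor}--\eqref{eq:Z} and Lemma \ref{lem:nc}(a). We find that $|z_u-z_{u'}|\le2^{1-t-2k}$ has probability at most $2^{-ck}$ in $(u,u',a)$. So, after discarding a negligible set of $a$,
\begin{equation}\label{eq:znc}
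\sup_{y\in\R}\Prob\bigl(|z_u-y|\le2^{-t-2k}\bigr)\le2^{-ck}.
\end{equation}

The word $v=v'v''$ has $|v'|=|v''|=N$. We keep it only if both $\log|f_{v'}'(x_0)|$ and $\log|f'_{v''}(x_0)|$ are within $k_0$ of $-\chi N$. By (G3) the discarded set is negligible. The word $w$ has length $N$. Put
\[
r_0=\eps^{d+1}2^{-W},\qquad r_-=r_02^{-4k_0},\qquad r_+=r_02^{4k_0}.
\]
The definitions were made so that
\begin{equation}\label{eq:sizes}
\frac{2^{-t}}{\eps|f_{av}'|}\quad\text{and}\quad2^sr_0|f'_{uav}|\quad\text{lie in}\quad[2^{-3k_0},2^{3k_0}].
\end{equation}

Let $\nu_w\le C\nu$ be the law of the projection of the sequence that follows $w$, given $w$. Remove from $\nu_w$ its negligible part on $E_\rho$, where $\rho=r_-/|f_w'(x_0)|$. Let $\rho_w$ be the image of the rest under $f_w$. It depends only on $w$ and the class. The function $G=\rho_w*\varphi_{r_-}$ satisfies
\begin{equation}\label{eq:inner}
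\|G\|_2^2\le\|G\|_\infty\le Cr_-^{-\kappa}|f_w'(x_0)|^{\kappa-1}.
\end{equation}
For $i=(\Ck,a,v,w)$ put $p_i=\mu(\Ck)\mu[bavw]/\mu[b]$. By (G2), applied to the suffixes $b$ and $w$, the measure $\nu$ equals $\sum_ip_i\,\E_{u\in\Ck}(f_{uav})_*\rho_w$ up to a negligible error.

Let $F=G*(\varphi_{r_-}-\varphi_{r_+})$, so that
\[
\rho_w=(\rho_w-G*\varphi_{r_-})+F+G*\varphi_{r_+}.
\]
Push this forward by $f=f_{uav}$ and convolve with $\psi_s$. The first term then has $L^1$ norm at most $C\|\psi_s'\|_1\|f'\|_\infty r_-$. Since $\int\psi_s=0$, the third has $L^1$ norm at most $C2^{-s}/(\|f'\|_\infty r_+)$. By \eqref{eq:sizes}, both are $O(2^{-k_0})$. So, up to a negligible error,
\begin{equation}\label{eq:decomp}
\nu*\psi_s=\psi_s*\sum_ip_iF_i,\qquad F_i=(f_{u_\circ av})_*\,\E_{u\in\Ck}(h_{u,v})_*F,\qquad h_{u,v}=f_{u_\circ av}^{-1}\circ f_{uav}.
\end{equation}

\subsection{The gain from averaging}
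Fix $\Ck$, $a$ and $w$. Let $v',v''$ be independent, each with the law $\mu$ conditioned on the words we kept.

\begin{lem}\label{lem:gap}
There is $c_1>0$, independent of $k_0$ and $\kappa$, such that
\[
\E_v\bigl\|\E_u(h_{u,v})_*F\bigr\|_2^2\le2^{-c_1k}\|G\|_2^2 .
\]
\end{lem}

\begin{proof}
Let $x_*=f_w(x_0)$ and $\bar\eps=\eps2^k$. Both $\bar\eps$ and $2^{-\lambda}$ are at most $\gamma_1^N\le\varrho$. Put
\[
V_{v''}(x)=f'_{v''}(x_*)/f'_{v''}(x).
\]
We have $h_{u,v}=f_{av}^{-1}\circ(\id+Z_u)\circ f_{av}$. Also $Z_u\circ f_{av}=z_u+O(2^{-t-\lambda})$, and $f'_{av'}\circ f_{v''}$ is constant up to a factor $1+O(\varrho)$. So, in every fixed norm $C^r(X')$,
\begin{equation}\label{eq:h}
h_{u,v}=\id+\frac{z_u}{f'_{av}(x_*)}V_{v''}+O(\bar\eps\varrho),
\end{equation}
where the main term is $O(\bar\eps)$. Multiply $h_{u,v}-\id$ by a fixed cut-off function, supported in $X'$ and equal to $1$ near $\bigcup_jf_j(X)$. This makes $h_{u,v}$ a diffeomorphism of $\R$.

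Normalize $\|G\|_2=1/2$. Then $\|F\|_2\le1$, $\|F'\|_2\le C/r_-$, and $F$ is supported within $C\varrho$ of $x_*$. We may replace $(h_{u,v})_*F$ by $U_{h_{u,v}}F$, with an error $O(\bar\eps)$. The quantity to be bounded becomes $\langle TF,F\rangle$, where $T=\E U_g$ and $g=h_{u',v}^{-1}h_{u,v}$, with $u,u',v$ independent. This $T$ is self-adjoint and non-negative. By Lemma \ref{lem:comm}, it suffices to prove
\begin{equation}\label{eq:goal}
\E\langle U_{\Gamma_d}F,F\rangle\le2^{-ck}.
\end{equation}

Write $v_j=v_j'v_j''$, and define $A_0=V_{v_0''}$ and $A_j=[A_{j-1},V_{v_j''}]$. By \eqref{eq:h}, \eqref{eq:bracket} and induction, $\Gamma_d-\id=O(\bar\eps^{d+1})$ in $C^1(\R)$. Moreover, for $|x-x_*|\le C\varrho$,
\[
\Gamma_d(x)=x+y+O(\bar\eps^{d+1}\varrho),\qquad y=A_d(x_*)\prod_{j=0}^d\frac{\hat z_j}{f'_{av_j}(x_*)} .
\]
Here $\hat z_0$ is the difference of two independent copies of $z_u$, and each other $\hat z_j$ is a signed sum of four. They are independent of the $v_j$. Since $\bar\eps^{d+1}\varrho/r_-\le2^{-W/2}$,
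\[
\langle U_{\Gamma_d}F,F\rangle=\frac1{2\pi}\int|\wh F(\xi)|^2e^{i\xi y}\,d\xi+O(2^{-k}).
\]
If $|\xi|r_0\notin[2^{-k},2^k]$, then $|\wh\varphi(r_-\xi)-\wh\varphi(r_+\xi)|\le C2^{-k/2}$. So it remains to bound $|\E e^{i\xi y}|$ when $|\xi|r_0\in[2^{-k},2^k]$.

We have
\[
A_j(x_*)=A_{j-1}'(x_*)+A_{j-1}(x_*)\,\Nl f_{v_j''}(x_*).
\]
By Lemma \ref{lem:nc}(b), $|A_j(x_*)|\ge2^{-k}|A_{j-1}(x_*)|$ except with probability $C2^{-\gamma k}$. Together with \eqref{eq:znc}, this shows that, outside an event of probability $2^{-ck}$,
\[
2^{-dk}\le|A_d(x_*)|\le C,\qquad2^{-t-2k}\le|\hat z_j|\le C2^{-t}\quad(0\le j\le d).
\]
Fix such values of the $\hat z_j$ and $v_j''$. By \eqref{eq:sizes} and the choice of $r_0$,
\[
2^{W-(4d+5)k}\le|\xi y|\le2^{W+(4d+5)k}.
\]
The words $v_j'$ are still independent, and $\xi y$ is a constant times the product of the numbers $1/f'_{av_j'}(f_{v_j''}x_*)$. Condition on all but $d_0$ of these factors. Split the law of each remaining factor into $O(n)$ pieces, according to sign and dyadic size, and rescale each piece to $[1/2,1]$. The resulting frequency lies between $2^{W/2}$ and $2^{2W}\le2^N$. So Lemma \ref{lem:nc}(d) gives the hypothesis of Theorem \ref{thm:bourgain}. The conditional expectation of $e^{i\xi y}$ is therefore $O(n^{d_0}2^{-\gamma'W/2})$. This proves \eqref{eq:goal}.
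\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:gain}]
Let $l_i$ be a power of $2$ with $l_i\asymp|f'_{u_\circ avw}|$. It takes $O(n)$ values, all at most $2^{-cn}$. Since $\bar\eps,r_+\le\gamma_1^N$, the support of $F_i$ and the intervals $f_{uavw}(X)$, $u\in\Ck$, all lie in one interval $I_i$ of length $C_1l_i$.

Discard the indices $i$ with $I_i\subset E_{2C_1l_i}$. Their total weight is negligible, because $\kappa$ is admissible. For the remaining indices, and for all $x$ and $l$,
\[
\sum_{i:\ l_i=l,\ x\in I_i}p_i\le Cl^{1-\kappa}.
\]
Indeed, the corresponding cylinders are disjoint, and they project into one ball of radius $2C_1l$ whose centre lies outside $E_{2C_1l}$. By Cauchy--Schwarz,
\[
\Bigl\|\sum_ip_iF_i\Bigr\|_2^2\le Cn\sum_ip_i\,l_i^{1-\kappa}\|F_i\|_2^2 .
\]
Put $\epsilon_i=\|\E_u(h_{u,v})_*F\|_2^2/\|G\|_2^2$. By \eqref{eq:inner} and \eqref{eq:sizes},
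\[
l_i^{1-\kappa}\|F_i\|_2^2\le C\epsilon_i\bigl(r_-|f'_{u_\circ av}(x_0)|\bigr)^{-\kappa}\le C\epsilon_i2^{\kappa s+7k_0}.
\]
By (G1), $p_i\le C\mu(\Ck)\mu[a]\mu[v']\mu[v'']\mu[w]$. So Lemma \ref{lem:gap} gives $\sum_ip_i\epsilon_i\le C2^{-c_1k}$. We now take $k_0=\lfloor\min\{c_1,1\}k/100\rfloor$. Then the main term of \eqref{eq:decomp} has squared $L^2$ norm at most $2^{\kappa s-c_1k/2}$. The ratio $k/s$ tends to a positive limit that does not depend on $\kappa$, so the proposition follows.
\end{proof}

\section{Proofs of Theorems \ref{thm:criterion}, \ref{thm:threshold}, \ref{thm:rational} and \ref{thm:generic}}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:criterion}}
Let $\kappa$ be admissible, and let $\max\{0,\kappa-c_0\}<\kappa_1<\kappa_2\le1$. We show that $\kappa_2$ is admissible. With $s_0=\lfloor\kappa_1s\rfloor$, write
\[
\nu*\varphi_{2^{-s}}=\nu*\varphi_{2^{-s_0}}+\sum_{s_0<j\le s}\nu*\psi_j .
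\]
By Proposition \ref{prop:gain}, this equals $G+H$ with $\|G\|_2^2\le C2^{\kappa_1s}$ and $\|H\|_1\le2^{-cs}$.

Let $2^{-s-1}<2\rho\le2^{-s}$, and define $E_\rho$ with the exponent $\kappa_2$. If $x\in E_\rho$, then $B(x,\rho)$ lies in the set $E'=\{\nu*\varphi_{2^{-s}}\ge c2^{\kappa_2s}\}$. This set has Lebesgue measure at most $C2^{-\kappa_2s}$. Hence
\[
\nu(E_\rho)\le C\int_{E'}\nu*\varphi_{2^{-s}}\le C\bigl(2^{-cs}+2^{-(\kappa_2-\kappa_1)s/2}\bigr),
\]
so $\kappa_2$ is admissible.

Starting from $\kappa=1$, after finitely many steps we reach an admissible $\kappa<c_0$. The functions $\nu*\psi_s$ have uniformly bounded supports, so Proposition \ref{prop:gain} now gives $\|\nu*\psi_s\|_1\le C2^{-cs}$. Also $\|\nu*\psi_s\|_\infty\le C2^s$. Hence $\sum_s\|\nu*\psi_s\|_q<\infty$ for $q>1$ close to $1$, and $\nu$ has a density in $L^q$. \qed

\subsection{Proofs of Theorems \ref{thm:threshold} and \ref{thm:rational}}
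If $h_\Phi>\chi$, then $\alpha>1/2$ by Theorem \ref{thm:formula}, and Theorem \ref{thm:criterion} applies. In general $H(\nu;\chi n)\le H(f_{\om|n})+o(n)$. The measure $\nu$ is exact dimensional \cite{FH}, so its dimension is at most $h_\Phi/\chi$. It is therefore singular when $h_\Phi<\chi$. This proves Theorem \ref{thm:threshold}. Theorem \ref{thm:rational} follows by Lemma \ref{lem:analytic}. \qed

\subsection{Proof of Theorem \ref{thm:generic}}
The root $s(\Phi)$ and the potential of the natural measure depend continuously on $\Phi$, with locally uniform H\"older bounds. By Proposition \ref{prop:open}, the systems for which the Gibbs measure of this potential has $\alpha>1/2$ form a $C^3$-open set. Theorem \ref{thm:criterion} applies on this set. By Theorem \ref{thm:formula}, the set contains all non-projective polynomial systems with $s(\Phi)>1$ and no exact overlaps. It remains to see that these are dense.

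Approximate a given system by polynomials such that $f_1$ and $f_2$ have different fixed points. If the result is projective, then $f_2$ is M\"obius in the linearizing coordinate of $f_1$. It is then determined by $f_1$ and its own $2$-jet at $x_0$. So adding a small multiple of $(x-x_0)^3$ to $f_2$ gives (A2), which is an open condition.

Finally, perturb the coefficients to make them algebraically independent over $\mathbb Q$. For $u\ne v$, the difference $f_u-f_v$ is an integer polynomial in $x$ and the coefficients. It is not the zero polynomial, as affine maps with disjoint images show. So there are no exact overlaps. \qed

\section{Applications}

\subsection{Families without transversality}
For rational maps, the exceptional null set in \cite{BSSS} can be replaced by a countable set that does not depend on the measure.

\begin{cor}
Let $\Phi^\lambda$ be systems of rational functions satisfying \textup{(A1)}, where $\lambda$ ranges over an open interval $U$ and $f_j^\lambda(x)$ is analytic in $(\lambda,x)$. Suppose that some member of the family is non-projective and some member has no exact overlaps. Then there is a countable set $E\subset U$ such that, for all $\lambda\notin E$, every Gibbs measure with $h_\mu>\chi_\mu(\Phi^\lambda)$ has an absolutely continuous projection.
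\end{cor}

\begin{proof}
Each identity $f_u^\lambda=f_v^\lambda$ with $u\ne v$ holds only on a discrete set of $\lambda$. For suitable $\tau,\tau',\om$, the analytic function $\lambda\mapsto(\Sw^\lambda_\tau-\Sw^\lambda_{\tau'})(\Pi^\lambda\om)$ is not identically zero. So (A2) also fails only on a discrete set. Apply Theorem \ref{thm:threshold}.
\end{proof}

If the potentials of $\mu_\lambda$ vary continuously with a common H\"older bound, Proposition \ref{prop:open} gives more. The parameters with a singular projection then lie in a countable, relatively closed subset of $\{\lambda:h_{\mu_\lambda}>\chi_{\mu_\lambda}\}$.

\subsection{Vertical translations of a polynomial}
Vertical translation families are studied in \cite[Section 10]{BSSS} for almost every translation, under restrictions on the contraction ratios and the overlaps. For translates of one polynomial, no such restriction is needed and no parameter is exceptional.

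\begin{cor}
Let $f$ be a real polynomial of degree at least $2$, and let $t_1,\dots,t_m$ be distinct reals such that $\Phi=\{f+t_j\}$ satisfies \textup{(A1)}. Then every Gibbs measure with $h_\mu>\chi_\mu$ has an absolutely continuous projection. In particular, $\Lambda$ has positive Lebesgue measure whenever $s(\Phi)>1$.
\end{cor}

\begin{proof}
Suppose that $f_u=f_v$. Comparing degrees gives $|u|=|v|$. Write the identity as $f(P)+t_i=f(R)+t_j$, where $P,R$ have the same degree and leading coefficient. If $P\ne R$, then $f(P)-f(R)$ is $P-R$ times a polynomial of positive degree, so it is not constant. Hence $P=R$ and $i=j$. By induction, $u=v$.

The fixed points of the maps are distinct. If (A2) fails, the proof of Lemma \ref{lem:analytic} gives an analytic $q$ on $X$ with $q=\Sw f+(f')^2q(f+t_j)$ for all $j$. Put $t=t_2-t_1$. Then $q(x)=q(x+t)$ on $f(X)+t_1$, and hence on the interval $X\cap(X-t)$. So $q$ extends to a periodic analytic function on $\R$. The functional equation continues to hold wherever $f'\ne0$. Letting $x\to\infty$ in it shows that $q$ tends to $0$ along a half-line. Thus $q=0$ and $\Sw f=0$, which is impossible. Theorem \ref{thm:threshold} now applies.
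\end{proof}

\subsection{Non-linear Bernoulli convolutions}

\begin{cor}
Let $\frac12<\lambda<1$ and $0<|\eps|<\frac14(1-\lambda)\min\{\lambda-\frac12,1-\lambda\}$. Then the stationary measure of the maps
\[
f_1(x)=\lambda x,\qquad f_2(x)=\lambda x+1+\eps x^2
\]
on $[0,2/(1-\lambda)]$, with equal probabilities, is absolutely continuous.
\end{cor}

\begin{proof}
The maps preserve the interval, and their derivatives lie in $(\frac12,1)$. So $h_\mu>\chi_\mu$. An invariant $q$ would satisfy $q(x)=\lambda^2q(\lambda x)$, hence vanish. This is impossible because $\Sw f_2<0$. So (A2) holds.

Suppose that $f_u=f_v$ with $u\ne v$. After cancelling a common suffix, we may assume that $u$ ends with $1$ and $v$ ends with $2$. Comparing degrees shows that $u$ ends with $21^a$ for some $a\ge1$. Then the polynomial $f_u=f_v$ is symmetric about the critical point $x_c=-\lambda/(2\eps)$ of $f_2$, and also about $\lambda^{-a}x_c$. So it is periodic, which is absurd. Apply Theorem \ref{thm:threshold}.
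\end{proof}

This includes the case where $1/\lambda$ is a Pisot number, in which the measure with $\eps=0$ is singular \cite{Er}. The same proof covers positive H\"older place-dependent probabilities with $h_\mu>\chi_\mu$.

\section{Open questions and further directions}

We do not know whether Theorem \ref{thm:threshold} holds for all non-projective analytic systems, without (A3). In a counterexample, for every $K$ and all large $n$, two distinct compositions of length $n$ would be closer than $2^{-K^n}$.

Our results say nothing about systems of M\"obius maps, for which the Schwarzian derivative vanishes. Some restriction is necessary there, because of the affine examples in \cite{SV}. Does Theorem \ref{thm:threshold} hold for every M\"obius system that is not conjugate to an affine one? This would cover the Blackwell measures and the random continued fractions of \cite{BSSS} for all supercritical parameters without exact overlaps.

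Finally, we have not treated the critical case $h_\Phi=\chi_\mu$. The number of derivatives used in Section \ref{sec:freq} grows as $\alpha$ approaches $1/2$, and it would be interesting to know whether a fixed finite smoothness suffices in Theorem \ref{thm:criterion}.

\end{document}
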